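\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}
\usepackage{hyperref}
\usepackage[margin=0.9in]{geometry}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{{\rm i}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Exp}{\mathrm{Exp}}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title{Half-space last passage percolation with an arbitrary wall}
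\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study exponential last passage percolation restricted to one side of an arbitrary staircase, with the boundary weights that keep a product measure stationary. Only the diagonal staircase is known to be exactly solvable. We prove that, in every non-axial direction, the height function has a scaling limit whenever the rescaled staircase converges to a continuous curve. The limit depends on the boundary only through this curve and one real parameter. This constructs the KPZ fixed point with an open boundary along any continuous space-time curve. It is obtained by evolving in full-space while repeatedly replacing the profile behind the curve with a fresh Brownian motion. For a straight line it is the half-space KPZ fixed point. In particular, the stationary distributions of Betea, Ferrari and Occelli hold for walls of every slope, and the exclusion process of rods of any length has GOE Tracy--Widom fluctuations at its critical entry rate. The convergence proof uses no half-space formula. It rests on time reversal and on a negative correlation between the past and the future of the interface.
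\end{abstract}

\section{Introduction}

\paragraph{Background and motivation.} One-dimensional interfaces in the Kardar--Parisi--Zhang (KPZ) class~\cite{KPZ86} have, at time $t$, fluctuations of order $t^{1/3}$ which are correlated over distances of order $t^{2/3}$. On the whole line their scaling limit is the KPZ fixed point~\cite{MQR21}, a Markov process driven by the directed landscape~\cite{DOV22,DV21}.

On a half-line, the growth rule at the origin survives in the limit. Kardar~\cite{Kar85} predicted a pinning transition, and Baik and Rains~\cite{BR01} established it for symmetrized last passage percolation (LPP), with the GOE Tracy--Widom law at the critical point. Multi-point limits followed in~\cite{SI04,BBCS18}, and one-point limits for polymers and ASEP in~\cite{IMS22,He24}. Betea, Ferrari and Occelli~\cite{BFO20} solved the stationary model. They found a two-parameter family of laws in the critical window, and conjectured that it is as universal as the Baik--Rains law~\cite{BR00} is in full-space. The associated process is described in~\cite{BFO22}. More recently, Zhang~\cite{Zha24} obtained the half-space KPZ fixed point from exact formulas for TASEP. Building on this, Dauvergne and Zhang~\cite{DZ26} constructed the half-space directed landscape, and Chen~\cite{Che26} proved convergence of half-space polynuclear growth to it.

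All these results rely on an integrable boundary. In LPP this means that the wall is the diagonal of the lattice, which reflects rows into columns. For a wall of slope $1/2$ we know of no formula. Yet walls of slope $1/\ell$ are the geometry of one of the oldest exclusion processes, the model of MacDonald, Gibbs and Pipkin~\cite{MGP68}, in which rods of length $\ell$ enter a half-line. For curved boundaries, to our knowledge, no limiting process has been constructed. The moving walls of~\cite{BBF24,FG26} are different: they block the leading particle, and they do not move the reservoir.

In this paper we remove the integrability of the boundary. The wall is any up-right path, and the first site of each row carries an exponential weight with a modified rate. Theorem~\ref{thm:main} shows that the height function converges as soon as the rescaled wall converges to a continuous curve. No modulus of continuity is needed, and the limit forgets both the lattice direction and the fine structure of the wall. The theorem also describes the limit in terms of the full-space directed landscape. For straight limiting walls we obtain the universality conjectured in~\cite{BFO20} for this whole class of boundaries (Corollary~\ref{cor:BFO}), the half-space KPZ fixed point (Theorem~\ref{thm:straight}), and the critical fluctuations of the rod model (Corollary~\ref{cor:rods}).

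The method is as follows. A wall acts on the stationary model by discarding the increments of the interface on its left and drawing new ones. On functions of the interface this is an orthogonal projection, so the dynamics is an alternating product of full-space steps and projections. Two nearby walls can then be exchanged one time step at a time. Each exchange costs a covariance between a function of the past and a function of the future. The future feels the wall where the interface is high. By time reversal, the past feels it where the interface is low. Harris' inequality therefore bounds the covariance by a product of two contact probabilities. An exact sum rule controls the sum over time of the first factor. A multi-scale argument shows that the second is small, except near the local maxima of the wall. These form a countable set and are treated separately.

Several ideas come from earlier work. Comparing two dynamics by pairing a forward and a backward evolution under a common product measure is the strategy of Quastel and Sarkar~\cite{QS23}, who use energy estimates and an integrable reference model. Our covariance bound is a variant of Newman's inequality~\cite{New80}. The sum rule and the covariance computations follow the stationary method of Bal\'azs, Cator and Sepp\"al\"ainen~\cite{BCS06}. Alternating products of a semigroup and a projection are known as Zeno products~\cite{Kat78,FP08}. Full-space pieces are glued in~\cite{ACS26} to build the periodic landscape, and half-space LPP far from the wall is compared with full-space in~\cite{Zha26}.

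\paragraph{Outline.} Section~\ref{sec:results} defines the model and states the results. In Section~\ref{sec:resampled} we rewrite walls as resampling operations and prove the locality estimate and the sum rule. Section~\ref{sec:stability} contains the main step, the stability of the stationary model under small displacements of the wall. Theorem~\ref{thm:main} is proven in Section~\ref{sec:asymptotics}, and the results on straight walls in Section~\ref{sec:straightproof}. Appendix~\ref{sec:known} states the results that we take from the literature.

\paragraph{Notations.} $\Exp(a)$ is an exponential variable of rate $a$, and $x_\pm=\max\{\pm x,0\}$. Brownian motions have variance $2$ per unit length. We write $\cL(x,s;y,t)$ for the directed landscape and $\cL^\rho$ for the half-space directed landscape of~\cite{DZ26}. The constants $C,c>0$ may change from line to line and never depend on $N$. Positions and times are rounded to the lattice without further mention.

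\section{Model and main results}\label{sec:results}

\subsection{Last passage percolation with a wall}

We describe the site $(i,j)\in\Z^2$ by its time $n=i+j$ and its position $k=i-j$. Thus $k\equiv n$ modulo $2$, and an up-right path changes its position by $\pm1$ at each step. A \emph{wall} is any such path $(\sw_n)_{n\geq0}$. On the domain $\{(n,k):k\geq\sw_n\}$ we place independent weights
\begin{equation}\label{eq:weights}
\omega_{n,k}=\begin{cases}\Exp(\alpha), & \text{if } k=\sw_n=\sw_{n-1}-1,\\ \Exp(1), & \text{otherwise,}\end{cases}
\end{equation}
where $\alpha\in(0,1)$ is the \emph{boundary rate}. In other words, the first site of each row has rate $\alpha$. Given an initial profile $H_0$, the height function is defined by
\begin{equation}\label{eq:recursion}
H_{n}(k)=\omega_{n,k}+\max\{H_{n-1}(k-1),H_{n-1}(k+1)\},
\end{equation}
with the value $-\infty$ outside the domain. The wall $0,1,0,1,\ldots$ gives the usual half-space model. We call it the \emph{diagonal wall}.

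\subsection{The stationary model and its scaling}

Let $\mu_\alpha$ be the law of the difference $\Exp(1-\alpha)-\Exp(\alpha)$ of two independent variables,
\begin{equation}\label{eq:mu}
\mu_\alpha(dz)=\alpha(1-\alpha)e^{\alpha z-z_+}dz .
\end{equation}
A profile is \emph{stationary} if its increments $H(k+2)-H(k)$ are independent with law $\mu_\alpha$. This property is preserved for every wall, see Section~\ref{sec:resampling}. With $\gamma=\alpha^2+(1-\alpha)^2$, set
\begin{equation}\label{eq:constants}
\begin{gathered}
p=\frac12\Big(\frac1{1-\alpha}-\frac1\alpha\Big),\qquad q=\frac12\Big(\frac1{1-\alpha}+\frac1\alpha\Big),\qquad v=\frac{1-2\alpha}{\gamma},\\
\sigma^2=\frac{\gamma}{2\alpha^2(1-\alpha)^2},\qquad \chi=\big(\alpha(1-\alpha)\gamma\big)^{-1/3},\qquad \kappa=\frac{2\chi^2}{\sigma^2}.
\end{gathered}
\end{equation}
The law $\mu_\alpha$ has mean $2p$ and variance $2\sigma^2$. The characteristic line is $k=vn$, which has slope $j/i=\alpha^2/(1-\alpha)^2$. We rescale around it:
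\begin{equation}\label{eq:scaling}
t=\frac nN,\qquad x=\frac{k-vn}{\kappa N^{2/3}},\qquad h^N_t(x)=\frac{H_n(k)-nq-kp}{\chi N^{1/3}},\qquad w^N_t=\frac{\sw_n-vn}{\kappa N^{2/3}}.
\end{equation}
The wall may depend on $N$. We keep $\alpha$ fixed in~\eqref{eq:scaling}, and let the boundary rate in~\eqref{eq:weights} be $\alpha_N$, in the critical window
\begin{equation}\label{eq:window}
\chi N^{1/3}(\alpha_N-\alpha)\to\lambda\in\R .
\end{equation}
Stationary profiles then converge to Brownian motions with drift $2\lambda$.

\subsection{Asymptotic result}

Let $g:[0,\infty)\to\R$ be continuous and let $\cP=\{0=t_0<t_1<\dots<t_r\}$ be a partition. Let $B_0,\ldots,B_r$ be two-sided Brownian motions with drift $2\lambda$ and $B_l(0)=0$, independent of each other and of $\cL$. Define
\begin{equation}
(\mathsf S_lf)(y)=\sup_{x\in\R}\big(f(x)+\cL(x,t_{l-1};y,t_l)\big),\qquad
(\mathsf R_lf)(x)=\begin{cases} f(x), & x\geq g(t_l),\\ f(g(t_l))+B_l(x-g(t_l)), & x<g(t_l),\end{cases}
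\end{equation}
and
\begin{equation}\label{eq:zeno}
Z^{\cP}_{t_l}f=\mathsf R_l\,\mathsf S_l\cdots\mathsf R_1\,\mathsf S_1\,\mathsf R_0f .
\end{equation}
In the next statement, lattice profiles are interpolated linearly, all profiles are extended as constants to the left of their wall, and convergence of profiles is locally uniform.

\begin{thm}\label{thm:main}
Let $\lambda\in\R$, let $g$ be continuous, and let $f:\R\to\R$ be continuous with $f(x)\leq A(1+|x|)$ for some $A$. There is a Markov process $(\fh_t)_{t\geq0}$ started from $f$, with transition laws depending only on $g$ and $\lambda$, such that the following holds for all times $0<s_1<\dots<s_d$.
\begin{itemize}
\item[(a)] Take any $\alpha\in(0,1)$, boundary rates satisfying~\eqref{eq:window}, and any walls with $w^N\to g$ uniformly on $[0,s_d]$. Assume that $h^N_0\to f$ and $h_0^N(x)\leq A(1+|x|)$. Then $(h^N_{s_1},\ldots,h^N_{s_d})$ converges in law to $(\fh_{s_1},\ldots,\fh_{s_d})$.
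\item[(b)] Along any sequence of partitions of $[0,s_d]$ which contain $s_1,\ldots,s_d$ and whose mesh tends to $0$, the vector $(Z^\cP_{s_1}f,\ldots,Z^\cP_{s_d}f)$ converges in law to the same limit.
\end{itemize}
\end{thm}

We call $\fh$ the \emph{KPZ fixed point with open boundary $g$ and parameter $\lambda$}. The proof of Theorem~\ref{thm:main} occupies Sections~\ref{sec:resampled}--\ref{sec:asymptotics}.

\begin{rem}
Every continuous $g$ is a limit of walls, because lattice paths can move at speed of order $N^{1/3}$ in the coordinates~\eqref{eq:scaling}. A diagonal argument then shows that the law of $\fh$ is continuous in $g$ for locally uniform convergence. A shear turns the pair $(g,\lambda)$ into $(g(t)+\lambda t,0)$, see Section~\ref{sec:resampling}. So the boundary parameter can also be read as a velocity of the wall.
\end{rem}

\subsection{Walls of arbitrary slope}

A wall of slope $m\in(0,\infty)$ in the $(i,j)$ plane is parallel to the characteristic line exactly when
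\begin{equation}\label{eq:critical}
\alpha=\frac{\sqrt m}{1+\sqrt m}.
\end{equation}
Let $F^{(\delta,u)}_{0,\,\mathrm{half}}$ be the distribution function of~\cite{BFO20}, given there in terms of a Fredholm Pfaffian.

\begin{cor}\label{cor:BFO}
Let $\alpha\in(0,1)$, assume~\eqref{eq:window}, and suppose that $\max_{n\leq N}|\sw_n-vn|=o(N^{2/3})$. Start from the stationary profile with parameter $\alpha_N$ which vanishes at $\sw_0$, after the centering in~\eqref{eq:scaling}. Then for all $u>0$ and $S\in\R$,
\begin{equation}
\lim_{N\to\infty}\Pb\big(h^N_1(u)\leq S\big)=F^{(\lambda,u)}_{0,\,\mathrm{half}}(S).
\end{equation}
\end{cor}

This covers rational and irrational slopes. It also covers almost every trajectory of a random walk with mean step $v$, although such a wall fluctuates much more than the height does.

For two sites $P,P'$ of the domain, let $L_N(P;P')$ be the largest weight of a path from $P$ to $P'$ inside the domain, not counting $P$. We center it by $q\,\Delta n+p\,\Delta k$ and divide it by $\chi N^{1/3}$, as in~\eqref{eq:scaling}.

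\begin{thm}\label{thm:straight}
\begin{itemize}
\item[(a)] For $g=0$, the process $\fh$ is the half-space KPZ fixed point. That is, it has the law of $\sup_{x\geq0}\big(f(x)+\cL^{-\lambda}(x,0;y,t)\big)$, $y\geq 0$.
\item[(b)] Let $\alpha\in(0,1)$, assume~\eqref{eq:window}, and suppose that $|\sw_n-vn|$ is bounded uniformly in $n$ and $N$. Let $P_1,\ldots,P_b$ be sites of the domain with a common time, and likewise $P'_1,\ldots,P'_d$. Suppose that their rescaled coordinates converge to $(x_i,s)$ and $(y_j,t)$, where $s<t$ and $x_i,y_j\geq0$. Then for all real $c_1,\ldots,c_b$, in law,
\begin{equation}\label{eq:wedges}
\Big(\max_i\big(c_i+L_N(P_i;P'_j)\big)\Big)_{j\leq d}\ \longrightarrow\ \Big(\max_i\big(c_i+\cL^{-\lambda}(x_i,s;y_j,t)\big)\Big)_{j\leq d}.
\end{equation}
\end{itemize}
\end{thm}

\subsection{The exclusion process of rods}

Fix an integer $\ell\geq1$ and consider rods which cover $\ell$ consecutive sites of $\{1,2,\ldots\}$. Each rod moves one step to the right at rate $1$ if the site ahead of it is free. A new rod enters at rate $\alpha$ whenever the sites $1,\ldots,\ell$ are free. The system starts empty, and $\tau_j$ denotes the entry time of the $j$th rod. The critical rate $1/(1+\sqrt\ell)$ was predicted in~\cite{LC03,SZL03}.

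\begin{cor}\label{cor:rods}
If $\alpha=1/(1+\sqrt\ell)$, then for all $S\in\R$,
\begin{equation}
\lim_{j\to\infty}\Pb\bigg(\frac{\tau_j-(1+\sqrt\ell)^2j}{\ell^{-1/6}(1+\sqrt\ell)^{4/3}j^{1/3}}\leq S\bigg)=F_{\rm GOE}(S).
\end{equation}
If instead the entry rate is $1/(1+\sqrt\ell)+\lambda\,\ell^{1/6}(1+\sqrt\ell)^{-4/3}j^{-1/3}$, the same variable converges in law to $\cL^{-\lambda}(0,0;0,1)$.
\end{cor}

\begin{rem}
The geometry of the wall is arbitrary in these results, but its weights are not: we need them to preserve a product measure. Critical walls with general weight distributions are not covered. We also work with one initial condition at a time, and we do not construct a four-parameter landscape for curved walls.
\end{rem}

\section{The resampled model}\label{sec:resampled}

\subsection{Walls as resampling operations}\label{sec:resampling}

In Sections~\ref{sec:resampled}--\ref{sec:asymptotics} we use $\alpha_N$ itself in the scaling~\eqref{eq:scaling}, and we call it $\alpha$. As functions of $\alpha$, the constants~\eqref{eq:constants} satisfy
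\begin{equation}\label{eq:derivatives}
p'=\sigma^2,\qquad q'=-v\sigma^2,\qquad v'=-\kappa\chi .
\end{equation}
By Taylor expansion, the change of scaling converges to the map $x\mapsto x+\lambda t$, $h\mapsto h-2\lambda x-\lambda^2t$. This shear preserves the law of $\cL$, and it turns $(g,\lambda)$ into $(g(t)+\lambda t,0)$, also in~\eqref{eq:zeno}. So we may take $\lambda=0$. Rescaled stationary profiles, denoted by $W$, are now centered random walks which converge to Brownian motion. Until the end of Section~\ref{sec:asymptotics}, times belong to $\TT=[0,1]\cap N^{-1}\Z$.

A \emph{free step} is one step of~\eqref{eq:recursion} on the whole line, with all weights $\Exp(1)$. We recall the Burke property in the form that we need.

\begin{lem}\label{lem:burke}
A free step maps a stationary profile $H_n$ to a stationary profile $H_{n+1}$. Modulo a common additive constant, $-H_n$ is then obtained from $-H_{n+1}$ by a free step with weights independent of the increments of $H_{n+1}$.
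\end{lem}

\begin{proof}
Take independent variables $I_k\sim\Exp(1-\alpha)$ and $J_k\sim\Exp(\alpha)$. Define two profiles by $H_{n+1}(k+1)-H_n(k)=I_k$ and $H_{n+1}(k-1)-H_n(k)=J_k$. The increments of $H_n$ are $I_k-J_{k+2}$, and the weights leading to $H_{n+1}$ are $\min\{I_k,J_{k+2}\}$. The increments of $H_{n+1}$ are $I_k-J_k$, and the weights leading from $-H_{n+1}$ to $-H_n$ are $\min\{I_k,J_k\}$. In each pair, the minimum is $\Exp(1)$ and is independent of the difference.
\end{proof}

The reversed process $-h_{1-t}$ is therefore a rescaled stationary model with parameter $1-\alpha$, in the same space coordinate $x$.

To \emph{resample at level} $x\in\R$, find the first site $z\geq x$. Keep the profile on $[z,\infty)$, and replace all increments to the left of $z$ by fresh independent stationary ones. Resampling at level $-\infty$ does nothing. A \emph{schedule} is any function $w:\TT\to[-\infty,\infty)$. We write $\T^w_{s,t}$ for the random map which resamples at level $w_s$, makes a free step, resamples at level $w_{s+1/N}$, and so on, ending with the resampling at time $t$. The \emph{free evolution} $\T_{s,t}$ corresponds to $w=-\infty$. All schedules use the same weights for their free steps, and all of them preserve stationarity.

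\begin{lem}\label{lem:wall}
If the schedule is a wall, the resampled process restricted to the domain has the law of the process~\eqref{eq:weights}--\eqref{eq:recursion}.
\end{lem}

\begin{proof}
The two recursions differ only at the site $(n,\sw_n)$ when $\sw_n=\sw_{n-1}-1$. There the resampled height equals $H_{n-1}(\sw_{n-1})+\zeta_-+\omega$, with independent $\zeta\sim\mu_\alpha$ and $\omega\sim\Exp(1)$. The variable $\zeta_-+\omega$ has Laplace transform $\big(\alpha+\frac{(1-\alpha)\alpha}{\alpha+z}\big)\frac1{1+z}=\frac{\alpha}{\alpha+z}$.
\end{proof}

We will use three elementary properties. First,
\begin{equation}\label{eq:variational}
\T^w_{s,t}f(y)=\max_x\big(f(x)+L^w(x,s;y,t)\big),
\end{equation}
where $L^w$ is a maximum over paths. At each time $r$, a path must arrive at a site which is at least $w_r$. If it arrives at the first such site, it may jump to any site on its left, collecting the corresponding change of the fresh walk. In particular, $\T^w_{s,t}$ is monotone, commutes with constants, and does not increase distances in the supremum norm.

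Second,
\begin{equation}\label{eq:attractive}
\tilde f-f\ \text{nondecreasing}\quad\Longrightarrow\quad\T^w_{s,t}\tilde f-\T^w_{s,t}f\ \text{nondecreasing}.
\end{equation}
Indeed, a free step puts the new difference at $k$ between the old differences at $k\pm1$, and resampling makes the difference constant on the left.

Third, for stationary initial data and any schedule, in unscaled variables,
\begin{equation}\label{eq:mean}
\E\big[H_n(k)-H_0(k_0)\big]=nq+(k-k_0)p .
\end{equation}
For large $k$ no resampling is felt, and~\eqref{eq:mean} follows from the proof of Lemma~\ref{lem:burke}. It extends to all $k$ because the increments of $H_n$ have mean $2p$.

\subsection{Locality}

The wall is not felt at distances much larger than $\tau^{2/3}$ during a time $\tau$. This follows from the equality of the means.

\begin{lem}\label{lem:local}
Let $\tau=t-s>0$, assume that $w_r\leq x_0$ for $r\in[s,t]$, and put $D=\T^w_{s,t}W-\T_{s,t}W$. Let $K\geq1$ and $y=x_0+K\tau^{2/3}$. Then:
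\begin{itemize}
\item[(a)] $\|D(y)\|_2\leq C\tau^{1/3}e^{-cK}$;
\item[(b)] with probability at least $1-Ce^{-cK}$, we have $0\leq D(y')\leq D(y)$ for all $y'\geq y$;
\item[(c)] $\|\T^w_{s,t}W(y')-W(x)\|_2^2\leq C\big(\tau^{2/3}+|x-x_0|+|y'-x_0|\big)$ for all $x,y'$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\pi$ be the maximizing path for $\T_{s,t}W(y)$. By Proposition~\ref{prop:known}(b), it stays to the right of $x_0$ with probability at least $1-Ce^{-cK}$. Suppose that it does. The free maximizer for $y'\geq y$ lies weakly to the right of $\pi$, so it is allowed under $w$, and $D(y')\geq0$. If the maximizer for $\T^w_{s,t}W(y')$ never meets $\pi$, it is a free path and $D(y')=0$. Otherwise let $P$ be its last meeting point with $\pi$. After $P$ it is a free path, so $D(y')$ is at most the difference of the two evolutions at $P$. Following $\pi$ from $P$ to $y$ shows that this difference is at most $D(y)$. This proves (b).

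Put $y_j=x_0+2^jK\tau^{2/3}$ and $X_j=D(y_j)-D(y_{j+1})$. Both evolutions are stationary walks at time $t$, so $\|X_j\|_4\leq C(2^jK)^{1/2}\tau^{1/3}$. By (b) and the Cauchy--Schwarz inequality,
\begin{equation}
\E D(y_j)_-\leq\E D(y_{j+1})_-+\|X_j\|_2\,\Pb(D(y_j)<0)^{1/2}\leq\E D(y_{j+1})_-+C\tau^{1/3}e^{-c2^jK}.
\end{equation}
We have $D(y_j)=0$ for large $j$, and $\E D(y_j)=0$ by~\eqref{eq:mean}. Hence $\|D(y_j)\|_1\leq C\tau^{1/3}e^{-c2^jK}$. Now (a) follows from $D(y)=\sum_jX_j$ and $\|X_j\|_2\leq\|X_j\|_1^{1/3}\|X_j\|_4^{2/3}$.

For (c), pass through the point $x_0+\tau^{2/3}$ at both times, and use (a) and Proposition~\ref{prop:known}(a).
\end{proof}

\subsection{A sum rule}

Let $\zeta_{t,i}$ be the rescaled fresh increments drawn at time $t$. Their total influence on the final height is bounded, however irregular the schedule is.

\begin{lem}\label{lem:sumrule}
Suppose that $w_t\leq C_1$ for all $t$, that $w_0\geq-C_1$, and that $|y|\leq C_1$. Let $x_*$ be the first site with $x_*\geq w_0$. Normalize $W(x_*)=0$ and put $h=\T^w_{0,1}W$. Then
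\begin{equation}
\sum_{t\in\TT}\sum_i\big|\Cov(h(y),\zeta_{t,i})\big|\leq C,
\end{equation}
where $C$ does not depend on the schedule.
\end{lem}

\begin{proof}
Let $\xi_i$ be the increments of $W$ to the right of $x_*$. The height $h(y)$ is a Lipschitz function of finitely many variables, and it is nonincreasing in each $\zeta_{t,i}$. So all the covariances in the statement are nonpositive.

Differentiate~\eqref{eq:mean} in $\alpha$, keeping the unscaled schedule fixed. By~\eqref{eq:mu}, the derivative of the left side is the sum of the covariances of the height with all initial and fresh increments. By~\eqref{eq:derivatives}, the derivative of the right side is $\sigma^2(k-k_0-vn)$. After rescaling, this reads
\begin{equation}\label{eq:sumrule}
\sum_{t,i}\big|\Cov(h(y),\zeta_{t,i})\big|=\sum_i\Cov(h(y),\xi_i)-2(y-x_*).
\end{equation}

It remains to bound the sum on the right. Let $R_0=4C_1+4$. The increments in $[x_*,R_0]$ contribute at most $C$, by Lemma~\ref{lem:local}(c). Next let $R=2^jR_0$ and $V=W(2R)-W(R)$. By~\eqref{eq:attractive}, the difference $h(R/2)-h(y)$ is nondecreasing in the increments of $W$. Harris' inequality~\cite{Har60} and Lemma~\ref{lem:local}(a) give
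\begin{equation}
\Cov(h(y),V)\leq\Cov(h(R/2),V)\leq\Cov\big(\T_{0,1}W(R/2),V\big)+Ce^{-cR}.
\end{equation}
Let $W'$ be obtained from $W$ by redrawing the increments in $[R,2R]$, keeping $W$ fixed on the left. The last covariance equals $\frac12\E\big[(\T_{0,1}W(R/2)-\T_{0,1}W'(R/2))(V-V')\big]$. The first factor vanishes unless one of the two maximizers starts to the right of $R$, which has probability at most $Ce^{-cR}$. Both factors are bounded by $\sup|W-W'|$, whose $L^4$ norm is at most $C\sqrt R$. Thus $\Cov(h(y),V)\leq Ce^{-cR}$, which is summable over $j$.
\end{proof}

\section{Stability under displacement of the wall}\label{sec:stability}

Fix a continuous function $g$ on $[0,1]$. For $a>0$, let $\cW_a$ be the set of schedules with $|w_t-g(t)|\leq a$ for all $t\in\TT$. Fix finitely many points $x_j>g(0)$ and $y_j>g(1)$, and real numbers $\theta_j,\theta_j'$ with $\sum_j\theta_j+\sum_j\theta'_j=0$. Put
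\begin{equation}
F_0(h)=e^{\I\sum_j\theta_jh(x_j)},\qquad F_1(h)=e^{\I\sum_j\theta'_jh(y_j)},\qquad\cE(w)=\E\big[F_0(W)F_1(\T^w_{0,1}W)\big].
\end{equation}
The value $\cE(w)$ does not depend on the additive normalization of $W$. We always take $a$ so small that $x_j>g(0)+a$ and $y_j>g(1)+a$.

\begin{thm}\label{thm:stability}
We have
\begin{equation}
\lim_{a\to0}\ \limsup_{N\to\infty}\ \sup_{w,w'\in\cW_a}\big|\cE(w)-\cE(w')\big|=0 .
\end{equation}
\end{thm}

\subsection{Negative correlation between past and future}

\begin{lem}\label{lem:cov}
Let $(\xi_i)$ be finitely many independent real variables with law $\mu$. Let $I$ be a set of indices and $\Pi$ the conditional expectation given $(\xi_i)_{i\notin I}$. Let $\varphi,\psi$ be bounded complex functions of $(\xi_i)$. Suppose that, for $i\in I$, changing $\xi_i$ from $u$ to $u'$ changes $\varphi$ by at most $\Delta_i^*(u,u')$ and $\psi$ by at most $\Delta_i(u,u')$ in modulus. Here $\Delta^*_i(u,u')$ is a nondecreasing function of the other variables, and $\Delta_i(u,u')$ a nonincreasing one. Then
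\begin{equation}
\big|\E[\varphi\,(\psi-\Pi\psi)]\big|\leq\frac12\sum_{i\in I}\iint\E\Delta_i^*(u,u')\;\E\Delta_i(u,u')\,\mu(du)\mu(du').
\end{equation}
\end{lem}

\begin{proof}
Starting from $(\xi_i)_{i\notin I}$, reveal the variables in $I$ one at a time. Let $\varphi_i(u)$ and $\psi_i(u)$ be the conditional expectations just after $\xi_i=u$ has been revealed. By orthogonality of martingale increments,
\begin{equation}
\E[\varphi\,(\psi-\Pi\psi)]=\frac12\sum_{i\in I}\iint\E\big[(\varphi_i(u)-\varphi_i(u'))(\psi_i(u)-\psi_i(u'))\big]\mu(du)\mu(du').
\end{equation}
The two factors are bounded by the averages of $\Delta_i^*(u,u')$ and $\Delta_i(u,u')$ over the variables not yet revealed. These averages are monotone in opposite directions, so Harris' inequality applies.
\end{proof}

For $w\in\cW_a$, $t\in\TT$ and a stationary profile $W$ at time $t$, define the gap
\begin{equation}\label{eq:gap}
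\Gamma_t(y)=\max_x\big(W(x)+L^w(x,t;y,1)\big)-\max_{x\leq g(t)+a}\big(W(x)+L^w(x,t;y,1)\big)\in[0,\infty].
\end{equation}
It is small when some nearly maximizing path starts close to the wall.

\begin{prop}\label{prop:exchange}
Let $w\leq w'$ belong to $\cW_a$, and let $b$ be the maximum of $\Pb(\Gamma_t(y_j)\leq a)$ over all $j$ and all $t$ with $w_t\neq w'_t$. Then
\begin{equation}
|\cE(w)-\cE(w')|\leq Cb+o(1)\qquad\text{as }N\to\infty,
\end{equation}
uniformly in $w,w'$. The constant $C$ does not depend on $a\leq1$.
\end{prop}

\begin{proof}
\emph{Step 1: telescoping.} Write $\langle\varphi,\psi\rangle=\E[\varphi(W)\psi(W)]$. We use this only when the product is invariant under adding a constant to $W$. Let $Q$ be the Markov operator of a free step, and $\Pi_x$ that of resampling at level $x$. The operator $\Pi_x$ is symmetric, and $\Pi_{x'}\Pi_x=\Pi_{x'}$ for $x\leq x'$. By Lemma~\ref{lem:burke}, the adjoint $Q^*$ is a free step applied to minus the profile. We have $\cE(w)=\langle F_0,\Pi_{w_0}Q\cdots Q\Pi_{w_1}F_1\rangle$. Replacing $w_t$ by $w_t'$ in increasing order of $t$ gives
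\begin{equation}\label{eq:telescope}
\cE(w)-\cE(w')=\sum_{t:\,w_t\neq w'_t}\big\langle\varphi_t,(1-\Pi_{w'_t})\psi_t\big\rangle,
\end{equation}
where
\begin{equation}
\varphi_t=Q^*\Pi_{w'_{t-1/N}}\cdots Q^*\Pi_{w'_0}F_0,\qquad\psi_t=\Pi_{w_t}Q\cdots Q\Pi_{w_1}F_1 .
\end{equation}
Thus $\psi_t(W)$ is the mean of $F_1(\T^w_{t,1}W)$. Likewise, $\varphi_t(W)$ is the mean of $F_0$ evaluated at minus the reversed evolution of $-W$, which runs from time $t$ down to time $0$ with schedule $w'$.

\emph{Step 2: monotonicity.} Fix $t$. Denote the sites at time $t$ by $\cdots<z_i<z_{i+1}<\cdots$, and put $\xi_i=W(z_{i+1})-W(z_i)$. Let $I=\{i:z_i<w'_t\}$, and normalize $W$ to vanish at the first site which is at least $w'_t$. Then $\Pi_{w_t'}$ is the operator $\Pi$ of Lemma~\ref{lem:cov}. For $i\in I$, put
\begin{equation}
V_{ij}=\max_{x\leq z_i}\big(W(x)-W(z_i)+L^w(x,t;y_j,1)\big)-\max_{x>z_i}\big(W(x)-W(z_{i+1})+L^w(x,t;y_j,1)\big).
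\end{equation}
This variable does not depend on $\xi_i$, and it is nonincreasing in every other increment of $W$. Raising $\xi_i$ from $u$ to $u'>u$ lowers $\T^w_{t,1}W(y_j)$ by exactly $\min\{(V_{ij}-u)_+,u'-u\}$. So for $\psi_t$ we may take
\begin{equation}
\Delta_i(u,u')=\sum_j|\theta'_j|\;\E\big[\min\{(V_{ij}-u)_+,u'-u\}\,\big|\,W\big],
\end{equation}
extended symmetrically in $u,u'$. It is nonincreasing in the other increments. The same construction for $\varphi_t$ gives a bound $\Delta_i^*$ which is nonincreasing in the increments of $-W$, and hence nondecreasing in those of $W$. Lemma~\ref{lem:cov} therefore applies to each term of~\eqref{eq:telescope}.

\emph{Step 3: the future factor.} If $|u|,|\xi_i|\leq a/2$ and $V_{ij}>u$, then $V_{ij}-\xi_i>-a$. Since $z_i<g(t)+a$, this implies $\Gamma_t(y_j)\leq a$. Also, $\Pb(|\xi_i|>a/2)\leq Ce^{-caN^{1/3}}$. Hence
\begin{equation}\label{eq:future}
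\E\Delta_i(u,u')\leq C|u-u'|\big(b+e^{-caN^{1/3}}\big)\qquad\text{for }|u|,|u'|\leq a/2 .
\end{equation}
For all $u,u'$, both $\Delta_i$ and $\Delta_i^*$ are at most $C|u-u'|$. Moreover $\Delta_i=0$ if $z_i<w_t$, so only $O(N^{5/3})$ pairs $(t,i)$ contribute. The values $u,u'$ not covered by~\eqref{eq:future} thus contribute $o(1)$ in total.

\emph{Step 4: the past factor.} Consider the stationary reversed model on the whole time interval, with schedule $w'$ and the normalization of Lemma~\ref{lem:sumrule}. Let $h^*$ be its final profile and $\zeta_{t,i}$ its fresh increments at time $t$. After the resampling at time $t$, its profile has the law of $-W$ up to a constant. The height at the first retained site is independent of the $\zeta_{t,i}$. Consequently, with $m_{ij}(u)=\E[h^*(x_j)\,|\,\zeta_{t,i}=-u]$,
\begin{equation}
\E\Delta^*_i(u,u')=\sum_j|\theta_j|\,|m_{ij}(u)-m_{ij}(u')| .
\end{equation}
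Each $m_{ij}$ is monotone. Writing $\mu$ for the law of $\xi_i$, we get
\begin{equation}
\frac12\iint|u-u'|\;\E\Delta_i^*(u,u')\,\mu(du)\mu(du')=\sum_j|\theta_j|\,\big|\Cov(h^*(x_j),\zeta_{t,i})\big| .
\end{equation}
By Lemma~\ref{lem:sumrule}, the sum of these terms over $t$ and $i$ is bounded. Together with~\eqref{eq:future}, this proves the claim.
\end{proof}

\subsection{The probability of contact with the wall}

Let $\eta=10^{-4}\sigma^{-2}$, with $\sigma$ evaluated at the limiting value of $\alpha$. We call $s\in(t,1]$ a \emph{record} of $t$ if
\begin{equation}
\max_{[t,s]}g-g(s)<\eta(s-t)^{2/3}.
\end{equation}
We say that $t$ is \emph{$(K,M,\tau_0)$-good} if it has records $s_1<\dots<s_M$ with $s_1-t>\tau_0$ and $s_{j+1}-t>(K+2)^3(s_j-t)$. This is an open condition on $t$.

\begin{prop}\label{prop:contact}
For every $\e>0$ there are $K$ and $M$ with the following property. For every $\tau_0>0$, all sufficiently small $a$, and all sufficiently large $N$, we have $\Pb(\Gamma_t(y)\leq a)\leq\e$ for every $(K,M,\tau_0)$-good $t\in\TT$, every $w\in\cW_a$ and every $y$.
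\end{prop}

\begin{proof}
We show that a perturbation of $W$ of bounded cost turns a small gap into a gap of size about $(s-t)^{1/3}$, for any one record $s$. Different records give disjoint events, so one of these events is unlikely.

Fix a record $s$ of $t$ with $\tau=s-t>\tau_0$. Put $x_0=\max_{[t,s]}g+a$. Then $w_r\leq x_0$ on $[t,s]$, and $w_s\geq x_0-2\eta\tau^{2/3}$ if $a$ is small and $N$ is large. Let $\phi$ equal $0$ on $(-\infty,x_0]$ and $1$ on $[x_0+\tau^{2/3},\infty)$, and be linear in between. Define
\begin{equation}
\widetilde W=W+K\tau^{1/3}\phi,\qquad h=\T^w_{t,s}W,\qquad\tilde h=\T^w_{t,s}\widetilde W .
\end{equation}

The logarithm of the density~\eqref{eq:mu} is $1$-Lipschitz. Shifting one unscaled increment by $u>0$ therefore gives a likelihood ratio with second moment at most $1+(e^u-1)^2$. In $\widetilde W$ the shifts tend to zero, and the sum of their squares is $\sigma^2K^2+o(1)$. Thus, for large $N$ and every event $\mathcal A$ which may also involve the later noise,
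\begin{equation}\label{eq:tilt}
\Pb(\mathcal A\text{ holds for }\widetilde W)\leq e^{\sigma^2K^2}\,\Pb(\mathcal A\text{ holds for }W)^{1/2}.
\end{equation}

Let $x_1=x_0+\tau^{2/3}$ and $z=x_0+\eta\tau^{2/3}$. By Proposition~\ref{prop:known}(c), with probability at least $1-Ce^{-cK}$ there is a path from $(x_1,t)$ to $(z,s)$ which stays to the right of $x_0$ and has weight at least $-K\tau^{1/3}/4$. In that case $\tilde h(z)\geq W(x_1)+3K\tau^{1/3}/4$. By Lemma~\ref{lem:local}(c), $h(z)\leq W(x_1)+K\tau^{1/3}/4$ with probability at least $1-CK^{-2}$. Therefore
\begin{equation}\label{eq:atz}
\Pb\big(\tilde h(z)-h(z)\geq K\tau^{1/3}/2\big)\geq1-CK^{-2}.
\end{equation}

The profile $h$ is stationary, and $|z-w_s|\leq3\eta\tau^{2/3}$. By the central limit theorem, for large $N$,
\begin{equation}
\Pb\big(|h(z)-h(w_s)|\geq K\tau^{1/3}/8\big)\leq3e^{-K^2/(768\eta)}\leq3e^{-12\sigma^2K^2}.
\end{equation}
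By~\eqref{eq:tilt}, the same event for $\tilde h$ has probability at most $2e^{-5\sigma^2K^2}$. Combining these bounds with~\eqref{eq:atz}, we can fix $K\geq4$, depending only on $\e$, such that $\tilde h(w_s)-h(w_s)\geq\tau^{1/3}$ with probability at least $1-\e/2$.

By~\eqref{eq:attractive}, the difference $\tilde h-h$ is nondecreasing. It is constant to the left of $w_s$, and it is at most $K\tau^{1/3}$. On the event just obtained, it therefore lies in $[\tau^{1/3},K\tau^{1/3}]$ everywhere. By monotonicity, the same is true at time $1$. So passing from $W$ to $\widetilde W$ raises the first maximum in~\eqref{eq:gap} by an amount in this interval. The second maximum does not change, since $\phi=0$ on $(-\infty,g(t)+a]$. If $a\leq\tau_0^{1/3}$, then~\eqref{eq:tilt} gives
\begin{equation}
\Pb(\Gamma_t(y)\leq a)\leq\frac\e2+e^{\sigma^2K^2}\,\Pb\big(\tau^{1/3}\leq\Gamma_t(y)\leq(K+1)\tau^{1/3}\big)^{1/2}.
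\end{equation}
For the $M$ records of a good time, the events on the right are disjoint. One of them has probability at most $1/M$, and it suffices to take $M$ large.
\end{proof}

\subsection{Short time intervals}

\begin{lem}\label{lem:short}
There is a function $\varrho$ with $\varrho(0+)=0$ such that, for every interval $I\subset[0,1]$ of positive length,
\begin{equation}
\limsup_{a\to0}\ \limsup_{N\to\infty}\ \sup\big|\cE(w)-\cE(w')\big|\leq\varrho(|I|),
\end{equation}
where the supremum is over $w,w'\in\cW_a$ which agree outside $I$.
\end{lem}

\begin{proof}
Enclose $I$ in an interval $[s,t]$ with endpoints in $\TT$ and length $\tau\leq2|I|$. Use the same noise for both schedules outside $[s,t]$. Let $h,h'$ be the two profiles at time $t$, and put $y=\max_{[s,t]}g+a+\tau^{1/2}$. Compare each of them with the free evolution from time $s$, using Lemma~\ref{lem:local} with $K=\tau^{-1/6}$. This shows that $\sup_{[y,\infty)}|h-h'|$ is small in probability when $\tau$ is small.

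The length of $[g(t)-2a,y]$ tends to zero with $a$ and $\tau$, uniformly in the position of $I$. Both profiles are stationary walks, so their oscillations on this interval are small in probability too. Hence $\sup_{[g(t)-2a,\infty)}|h-h'|$ is small in probability. For large $N$, the next free step followed by resampling uses only these values, and later steps do not increase the supremum distance. Since $F_1$ is bounded and Lipschitz, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
It suffices to compare $w\in\cW_a$ with the largest schedule $g+a$. Fix $\e>0$ and take $K,M$ from Proposition~\ref{prop:contact}. Let $U^+$ be the set of times in $(0,1)$ which are $(K,M,\tau_0)$-good for some $\tau_0>0$. Define $U^-$ in the same way with time reversed. Both sets are open. The constants $K,M$ can be chosen to serve for both directions of time.

Suppose that $t\in(0,1)$ is not a strict local maximum of $g$. Then there are times $s\neq t$ arbitrarily close to $t$ with $g(s)\geq g(t)$. Assume that this happens on the right of $t$. The last maximizer of $g$ on $[t,s]$ is then larger than $t$, and it is a record of $t$. So $t$ has records arbitrarily close to it, and $t\in U^+$. In the other case $t\in U^-$.

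Strict local maxima are countable. Hence $[0,1]\setminus(U^+\cup U^-)$ is a countable compact set. Cover its $j$th point by a relatively open interval $I_j$ with $\varrho(|I_j|)\leq2^{-j}\e$, and keep a finite subcover. The rest of $[0,1]$ is a compact subset of $U^+\cup U^-$. It can thus be split into sets $S^+$ and $S^-$ of times which are $(K,M,\tau_0)$-good in the forward and in the backward direction, with a common $\tau_0$.

We now raise $w$ to $g+a$ in three stages. All intermediate schedules lie in $\cW_a$. First raise it on $S^+$. By Propositions~\ref{prop:exchange} and~\ref{prop:contact}, this changes $\cE$ by at most $C\e+o(1)$ when $a$ is small. Next raise it on $S^-$. Since $\cE$ can equally be computed in the reversed model, the same propositions give the same bound. Finally raise it on the finitely many intervals $I_j$, one at a time. By Lemma~\ref{lem:short}, this costs at most $\e$ in the limit $N\to\infty$, $a\to0$. As $\e$ is arbitrary, the theorem follows.
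\end{proof}

\section{Large time asymptotics: proof of Theorem~\ref{thm:main}}\label{sec:asymptotics}

\subsection{Stationary initial data}

Let $B$ be a Brownian motion, independent of all other noise. In this section we normalize $B$ and $W$ to vanish at $g(0)$.

\begin{prop}\label{prop:stationary}
Let $w=w^N$ be walls converging uniformly to $g$ on $[0,1]$. Then the pair $(W,\T^w_{0,1}W)$ converges in law in $C([g(0),\infty))\times C([g(1),\infty))$. The pair $(B,Z_1^\cP B)$ converges to the same limit as the mesh of $\cP$ tends to $0$.
\end{prop}

\begin{proof}
For a partition $\cP$ of $[0,1]$ and $a\geq0$, let $w^{\cP,a}$ be the schedule which equals $g(t_l)+a$ at the times $t_l$, and $-\infty$ at all other times. Its evolution consists of finitely many free evolutions and resamplings. In each free evolution, the maximizers for endpoints in a compact set start in a compact set with high probability, by Proposition~\ref{prop:known}(b) and the ordering of maximizers. So Proposition~\ref{prop:known}(d) and Donsker's theorem show that the stationary evolution under $w^{\cP,a}$ converges to~\eqref{eq:zeno} with boundary $g+a$. In particular $Z^\cP_1B$ has Brownian increments. Together with Lemma~\ref{lem:local}(c), this gives tightness of both families in the statement.

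Put $\cE^\cP=\E[F_0(B)F_1(Z_1^\cP B)]$. Moving the boundary by $a$ is equivalent to moving all test points by $-a$. Both profiles are Brownian, so
\begin{equation}\label{eq:step1}
\Big|\lim_{N\to\infty}\cE(w^{\cP,a})-\cE^\cP\Big|\leq C\sqrt a .
\end{equation}

Now fix $a>0$, and let $\bar w=\max\{w,w^{\cP,a}\}$. Suppose that the mesh is small and $N$ is large, so that $w\leq g(t_l)+a/2$ on $[t_{l-1},t_l]$ for all $l$. We pass from $\bar w$ to $w^{\cP,a}$ by removing the resamplings in $(t_{l-1},t_l)$, for one $l$ at a time. The profile at time $t_{l-1}$ is stationary, and the resampling at time $t_l$ retains only the heights on $[g(t_l)+a,\infty)$. Lemma~\ref{lem:local}(a),(b), applied between these two resamplings, gives
\begin{equation}\label{eq:step2}
\limsup_{N\to\infty}\big|\cE(\bar w)-\cE(w^{\cP,a})\big|\leq C\sum_l\exp\big(-ca(t_l-t_{l-1})^{-2/3}\big).
\end{equation}
The right side tends to $0$ with the mesh.

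Finally, $w$ and $\bar w$ both belong to $\cW_a$ for large $N$, up to rounding. Given $\e>0$, choose $a$ by Theorem~\ref{thm:stability}. With~\eqref{eq:step1} and~\eqref{eq:step2}, we obtain $\limsup_N|\cE(w)-\cE^\cP|\leq\e$ for all sufficiently fine $\cP$. Hence $\cE(w)$ and $\cE^\cP$ both converge, to the same limit. These characteristic functions determine the joint law of the two profiles modulo a common constant. With tightness, this proves the claim.
\end{proof}

\subsection{General initial data}

The map $Z_1^\cP$ also has the form~\eqref{eq:variational}, with a kernel that we denote by $L^\cP$.

\begin{lem}\label{lem:growth}
Fix $C_1$ and $\theta>0$. The random variable
\begin{equation}
\sup_{x,y\geq-C_1}\big(L^w(x,0;y,1)+\theta x-3\theta y_+\big)
\end{equation}
is bounded above in probability, uniformly in large $N$ and in schedules with $w\leq C_1$ and $w_0\geq-C_1$. The same holds for $L^\cP$, uniformly in $\cP$, if $|g|\leq C_1$.
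\end{lem}

\begin{proof}
Let $W^\theta$ be a stationary profile for the parameter $\alpha+\theta/(\chi N^{1/3})$. In our coordinates it is a walk with drift $2\theta+o(1)$, and so is $h^\theta=\T_{0,1}W^\theta$. Let $\pi$ be the maximizing path for $h^\theta(R)$. By Proposition~\ref{prop:known}(b) for this parameter, $\pi$ stays in $[C_1+1,2R]$ with high probability when $R$ is large.

On this event, consider a path from $(x,0)$ to $(y,1)$ allowed by $w$. Its portions to the right of $\pi$ are free paths. If it meets $\pi$, replace an initial portion to the right of $\pi$ by the corresponding portion of $\pi$, and do the same with a final portion. Since $\pi$ is maximizing for $W^\theta$, this gives
\begin{multline}
L^w(x,0;y,1)\leq L^w\big(\min\{x,\pi(0)\},0;\min\{y,R\},1\big)\\
+\big(W^\theta(\pi(0))-W^\theta(x)\big)\mathbf 1_{x>\pi(0)}+\big(h^\theta(y)-h^\theta(R)\big)\mathbf 1_{y>R}.
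\end{multline}
Paths which stay to the right of $\pi$ have weight at most $h^\theta(y)-W^\theta(x)$, and so they obey the same bound. For paths which stay to its left, the bound is trivial.

The first term on the right involves only points $x',y'$ in a compact set. It is at most $\T^w_{0,1}W(y')-W(x')$, which is bounded in probability by Lemma~\ref{lem:local}(c) and stationarity. Up to terms bounded in probability, the other two terms are at most $-\theta x$ and $3\theta y_+$, because both walks have drift $2\theta+o(1)$.

If all intermediate positions are restricted to a compact set, then $L^\cP$ is the locally uniform limit in law of the corresponding restriction of the kernel for $w^{\cP,0}$. It thus inherits the bound, and the restriction is removed by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat the single time $1$. Let $\T_n$ denote either a sequence of wall evolutions as in (a), or a sequence $Z_1^{\cP_n}$ as in (b). Let $W_n$ be the corresponding stationary profile, and let $f_n\to f$ satisfy $f_n(x)\leq A(1+|x|)$. Fix $R_0$ and a bounded Lipschitz function $\Phi$ on $C([g(1),R_0])$. Write $\T_n^R$ for the map~\eqref{eq:variational} with the maximum restricted to $x\leq R$.

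Fix $\e>0$. By Lemma~\ref{lem:growth} and the tightness of $\T_nW_n$, there is $R_1$ such that $\T_nW_n=\T_n^{R_1}W_n$ on $[g(1),R_0]$ with probability at least $1-\e$. Let $\tilde f$ be any profile which is bounded below by $-A'$ up to $R_1$ and satisfies $\tilde f(x)\leq A'(1+|x|)$. Comparison with $W_n$ bounds $\T_n^{R_1}\tilde f$ from below, and Lemma~\ref{lem:growth} with $\theta>A'$ bounds the contribution of large $x$. So for all $R$ beyond a threshold depending on $A'$ and $\e$,
\begin{equation}\label{eq:truncation}
\Pb\big(\T_n\tilde f=\T_n^R\tilde f\text{ on }[g(1),R_0]\big)\geq1-2\e .
\end{equation}

Let $\beta\geq0$ be a bounded continuous function on $C([g(0),R])$, supported in the $\e$-neighborhood of $f-f(g(0))$, with $\E\beta(B)>0$. Such a function exists because Wiener measure has full support. Weight the law of $W_n$ by $\beta(W_n)/\E\beta(W_n)$. Under the weighted law, $f(g(0))+W_n$ is within $2\e$ of $f_n$ between the wall and $R$, with probability tending to one. Beyond $R$ it continues as an unweighted walk. Thus~\eqref{eq:truncation} applies to it with probability at least $1-\e$, for a constant $A'$ which does not depend on $R$. It also applies to $f_n$. Since $\T_n^R$ does not increase supremum distances,
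\begin{equation}\label{eq:transfer}
\limsup_{n\to\infty}\bigg|\E\Phi(\T_nf_n)-\frac{\E\big[\beta(W_n)\,\Phi\big(f(g(0))+\T_nW_n\big)\big]}{\E\beta(W_n)}\bigg|\leq C\e .
\end{equation}
By Proposition~\ref{prop:stationary}, the ratio converges to a limit which is the same for all the sequences under consideration. The same coupling shows that $\T_nf_n$ is tight. Letting $\e\to0$, we conclude that $\T_nf_n$ converges in law, and that the limit depends only on $f$ and $g$.

By translation and a change of the scaling parameter $N$, this conclusion holds between any two times, which may also vary with $N$ and converge. It defines the transition laws of $\fh$. By Lemma~\ref{lem:growth}, the profile at time $s_1$ has a linear upper bound with a tight constant. By Skorokhod's representation theorem, we may apply the result again with this profile as initial data. Induction and the Markov property of the approximating processes give the joint convergence at $s_1,\ldots,s_d$, and the Markov property of the limit.
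\end{proof}

\section{Straight walls: proof of Theorem~\ref{thm:straight} and its corollaries}\label{sec:straightproof}

We return to the scaling~\eqref{eq:scaling} with fixed $\alpha$. For $\alpha=1/2$ we have $v=p=0$ and $q=\chi=\kappa=2$.

\begin{proof}[Proof of Theorem~\ref{thm:straight}]
(a) Apply Theorem~\ref{thm:main} to the diagonal wall. Its passage times converge locally uniformly to $\cL^{-\lambda}$, by Proposition~\ref{prop:knownhalf}(a). By~\eqref{eq:truncation}, the maximum over the starting point can be restricted to a compact set. This identifies the limit.

(b) Denote the two vectors in~\eqref{eq:wedges} by $Y_N$ and $Y$. It suffices to show that $\E\Phi(Y_N)\to\E\Phi(Y)$ for bounded, Lipschitz, nondecreasing $\Phi$.

For the upper bound, use the initial profile $f(x)=\max_i(c_i-r|x-x_i|)$ at time $s$. Its evolution dominates $Y_N$ up to $o(1)$. By Theorem~\ref{thm:main} and part (a), it converges to $\sup_x(f(x)+\cL^{-\lambda}(x,s;y_j,t))$. This decreases to $Y$ as $r\to\infty$. Hence $\limsup\E\Phi(Y_N)\leq\E\Phi(Y)$.

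For the lower bound, we first move each starting point away from the wall. Fix $\e>0$ and a small $\tau>0$. Relative to $P_i$, consider the points with rescaled displacement $((2^{-l}\tau)^{2/3},2^{-l}\tau)$ for $0\leq l\leq l_0$, where $2^{-l_0}\tau N$ is of order $N^{1/4}$. The point with index $l_0$ can be reached from $P_i$ inside the domain: take the pointwise maximum of the wall and any lattice path between the two points. Weights are nonnegative, so this piece has rescaled weight at least $-CN^{-1/12}$.

Join consecutive points by the best path in the tube of Proposition~\ref{prop:known}(c), with $\Delta=1/4$. These tubes avoid the wall for large $N$. The $l$th piece has weight at least $-(K+l)(2^{-l}\tau)^{1/3}$, except with probability $Ce^{-c(K+l)}$. Choose $K$ large and then $\tau$ small. With probability at least $1-\e$, the passage time from each $P_i$ to $(z_i,s+\tau)$, where $z_i=x_i+\tau^{2/3}+o(1)$, is then at least $-\e$.

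Next take a much smaller time $\tau'$, and put $s'=s+\tau+\tau'$ and $J_i=[z_i-\tau'^{2/3},z_i+\tau'^{2/3}]$. By Proposition~\ref{prop:known}(d) and the scaling of $\cL$, with high probability the free passage times from $(z_i,s+\tau)$ to all points of $J_i$ at time $s'$ are at least $-\e$. With high probability the corresponding paths also avoid the wall. Indeed, by Proposition~\ref{prop:known}(b) and the ordering of maximizers, they stay to the right of the stationary maximizer ending at $(z_i-\tau^{2/3}/2,s')$, which does not reach the wall.

Let $\hat f(x)=\max\{c_i-2\e:x\in J_i\}$, with $\max\emptyset=-\infty$, and let $\T$ be the wall evolution from time $s'$ to the time of the $P'_j$. With probability at least $1-2\e$, the vector $Y_N$ dominates the values of $\T\hat f$ at the $P'_j$. Choose a continuous function $f_M\leq\max\{\hat f,-M\}$ with $f_M(x_i+\tau^{2/3})\geq c_i-2\e$ for all $i$. Then $\T f_M\leq\max\{\T\hat f,\T0-M\}$. By Theorem~\ref{thm:main} and part (a), $\T0$ is tight, and $\T f_M$ converges in law to a vector which dominates
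\begin{equation}
\Big(\max_i\big(c_i-2\e+\cL^{-\lambda}(x_i+\tau^{2/3},s';y_j,t)\big)\Big)_{j\leq d}.
\end{equation}
Let $M\to\infty$, and then let $\tau',\tau,\e\to0$. By continuity of $\cL^{-\lambda}$, we obtain $\liminf\E\Phi(Y_N)\geq\E\Phi(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BFO}]
The initial profile converges to a Brownian motion with drift $2\lambda$, and it has a linear upper bound with a tight constant. By Theorem~\ref{thm:main} with $g=0$, the limit of $h_1^N(u)$ exists and is the same for all $\alpha$ and all admissible walls. We compute it for the diagonal wall, with its origin placed at the site $(i,j)=(1,1)$.

By the Burke property~\cite{BCS06}, the height increments along the row $j=1$ are independent $\Exp(1-\alpha_N)$ variables, independent of the weights above this row. This is the model of Proposition~\ref{prop:knownhalf}(b). Its endpoint $(n,n-k)$ is reached after $N=2n-k-2$ steps. Its rescaled position tends to $u$, and $\delta=\lambda$. The centering $qN=4n-2k-4$ and the scale $\chi N^{1/3}\sim2^{4/3}n^{1/3}$ agree with those in that proposition.
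\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rods}]
Let $G(i,j)$ be the time at which the left end of rod $j$ reaches the site $i-\ell(j-1)\geq1$. A rod can move once it has made its previous move and the rod ahead has cleared the next site. So
\begin{equation}
G(i,j)=\max\{G(i-1,j),G(i,j-1)\}+\Exp(1)\qquad\text{for }i>1+\ell(j-1).
\end{equation}
For $i=1+\ell(j-1)$ we have $G(i,j)=G(i,j-1)+\Exp(\alpha)$, with $G(1,0)=0$. This is the model~\eqref{eq:weights}--\eqref{eq:recursion} with a periodic wall of slope $1/\ell$. Moreover, $\tau_j-\tau_1$ is the passage time between two sites of the wall which are $N=(1+\ell)(j-1)$ steps apart. At the rate~\eqref{eq:critical}, the centering is $(1+\sqrt\ell)^2(j-1)$, and $\chi^3N=\ell^{-1/2}(1+\sqrt\ell)^4(j-1)$. The claim follows from Theorem~\ref{thm:straight}(b) and Proposition~\ref{prop:knownhalf}(c).
\end{proof}

\appendix

\section{Results used from the literature}\label{sec:known}

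The first proposition concerns the free evolution in the coordinates~\eqref{eq:scaling}. The constants are uniform for $\alpha$ in a compact subset of $(0,1)$. We write $\tau=t-s\geq1/N$, and $W$ is stationary with the parameter used in the scaling.

\begin{prop}\label{prop:known}
\begin{itemize}
\item[(a)] $\|\T_{s,t}W(x)-W(x)\|_2\leq C\tau^{1/3}$.
\item[(b)] The maximizing path $\pi$ for $\T_{s,t}W(y)$ satisfies $\Pb\big(\max_r|\pi(r)-y|\geq K\tau^{2/3}\big)\leq Ce^{-cK}$ for all $K\geq1$.
\item[(c)] Fix $\Delta>0$, let $|x-y|\leq2\tau^{2/3}$, and let $N\tau$ be large. Consider the paths from $(x,s)$ to $(y,t)$ which stay within distance $\Delta\tau^{2/3}$ of the straight segment. For $K\geq1$, their largest rescaled weight is at least $-K\tau^{1/3}$ with probability at least $1-Ce^{-cK}$. Here $C,c$ depend on $\Delta$.
\item[(d)] For fixed $\alpha$, the rescaled free passage times converge in law to $\cL$, uniformly on compact sets. By shear invariance of $\cL$, the same holds in the coordinates given by $\alpha_N$ under~\eqref{eq:window}.
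\end{itemize}
\end{prop}

Part (a) is the variance bound of~\cite{BCS06}; see~\cite{EGO22} for uniform constants. Stationary maximizers are distributed as initial segments of semi-infinite geodesics~\cite{Sep18}. So (b) is a weak form of the bound $Ce^{-cK^3}$ for these geodesics in~\cite[Section~1.2]{BBB23}. Part (c) is~\cite[Theorem~4.2(iii)]{BGZ21}, combined with the estimate of the mean passage time which follows from~\cite{LR10}. Part (d) is~\cite[Theorem~1.7]{DV21}.

The second proposition concerns the diagonal wall. It is used only in Section~\ref{sec:straightproof}, to identify limits.

\begin{prop}\label{prop:knownhalf}
\begin{itemize}
\item[(a)] \cite{DZ26} For $\alpha=1/2$ and boundary rates as in~\eqref{eq:window}, the rescaled passage times converge in law to $\cL^{-\lambda}$, uniformly on compact subsets of $\{x,y\geq0,\ s<t\}$. The limit is continuous, has independent increments in time, and satisfies the metric composition law. For fixed $s<t$ and bounded $y$, it decays quadratically in $x$.
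\item[(b)] \cite{BFO20} On $\{1\leq j\leq i\}$, take weight $0$ at $(1,1)$, rate $\frac12+\delta2^{-4/3}n^{-1/3}$ on the rest of the diagonal, rate $\frac12-\delta2^{-4/3}n^{-1/3}$ on the rest of the first row, and rate $1$ elsewhere. Let $L$ be the passage time from $(1,1)$ to $(n,n-k)$, where $k=u2^{5/3}n^{2/3}$ and $u>0$. Then $\Pb\big(L\leq4n-2k+2^{4/3}n^{1/3}S\big)\to F^{(\delta,u)}_{0,\,\mathrm{half}}(S)$.
\item[(c)] \cite{BR01,BBCS18} The variable $\cL^0(0,0;0,1)$ has the GOE Tracy--Widom distribution $F_{\rm GOE}$.
\end{itemize}
\end{prop}

\end{document}
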